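# The Galois representations of Hilbert modular forms of partial weight one are de Rham

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $p$-adic Galois representation of a cuspidal Hilbert eigenform of partial weight one is de Rham at every place above $p$, and satisfies local–global compatibility there up to semisimplification. There is no hypothesis on $p$, on the level, or on the residual representation. The proof realises weight one forms in the cohomology of a periodic complex built from the differential operators on locally analytic completed cohomology.

## 1. Introduction

Fix a prime $p$ and an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. Let $C$ be the completion of $\overline{\mathbb Q}_p$. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$.

Let $F$ be a totally real field and $\Sigma$ its set of embeddings. A cuspidal representation $\pi$ of $\mathrm{GL}_2(\mathbb A_F)$ has *weight* $(k,w)$, where $k_\tau\ge1$ and $k_\tau\equiv w \pmod 2$, if each $\pi_\tau$ is the discrete series or limit of discrete series of weight $k_\tau$ and central character $t\mapsto t^{-w}$. It has *partial weight one* if some but not all $k_\tau$ equal $1$.

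Put $r(\pi_v)=\mathrm{rec}(\pi_v\otimes|\det|^{-1/2})$. For $\pi$ of partial weight one, Jarvis [Ja] used congruences to construct an irreducible $\rho_\pi:G_F\to \mathrm{GL}_2(\overline{\mathbb Q}_p)$ with $\mathrm{WD}(\rho_\pi|_{G_{F_v}})^{\rm ss}\cong r(\pi_v)^{\rm ss}$ for all $v\nmid p$. At unramified places, geometric Frobenius has characteristic polynomial $X^2-T_vX+q_vS_v$.

**Theorem A.** *Let $\pi$ have partial weight one and let $v\mid p$. Then $\rho_\pi|_{G_{F_v}}$ is de Rham, with $\tau$-labelled Hodge–Tate weights*
$$a_\tau=\tfrac12(w+2-k_\tau),\qquad b_\tau=\tfrac12(w+k_\tau).$$

**Theorem B.** *In this situation $\mathrm{WD}(\rho_\pi|_{G_{F_v}})^{\rm ss}\cong r(\pi_v)^{\rm ss}$. If $\pi_v$ is not special, then $\rho_\pi|_{G_{F_v}}$ is potentially crystalline and $\mathrm{WD}(\rho_\pi|_{G_{F_v}})^{\text{F-ss}}\cong r(\pi_v)$. In particular it is crystalline whenever $\pi_v$ is unramified.*

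When $\pi_v$ is special, we do not prove that the monodromy operator is nonzero.

### Previous results

If all $k_\tau\geq2$, these statements are due to Blasius–Rogawski, Saito, Kisin, T. Liu and Skinner; see [Sk]. If all $k_\tau=1$, a twist of $\rho_\pi$ has finite image (Deligne–Serre, Rogawski–Tunnell).

In partial weight one, the best previous results come from analytic continuation of crystalline periods. Newton [New, §1] notes that an argument of Jorza gives crystallinity when $\pi$ is unramified above $p$ with *distinct* Satake parameters. Boxer and Pilloni [BP] treat principal series with *distinct* inducing characters, for a wider class of automorphic representations.

That method needs two refinements. It does not apply, even after base change, if $\pi_v$ is special or is induced from two equal characters. In these cases, to my knowledge, $\rho_\pi$ was not known to be Hodge–Tate. The non-CM examples of Moy and Specter [MS] have a special component. Our proof of Theorem A makes no reference to $\pi_v$.

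### Method

Pan [P1, P2] showed that the operators which obstruct a representation in completed cohomology from being de Rham are differential operators on a sheaf $\mathcal O^{\rm la}$. A Poincaré lemma (his $\bar d$-resolution) relates their kernels to classical forms. He deduced that de Rham implies classical. Jiang [Ji1, Ji2] extended this to Hilbert modular forms of regular weight. For classicality in irregular weight see [P1, BCGP].

We use the idea in the opposite direction. Let $\theta_\tau$ be a partial Sen operator and $\Delta_\tau$ the Dirac operator of the corresponding $\mathfrak{sl}_2$. Both square to the Casimir operator, so $\Delta_\tau\pm\theta_\tau$ define a periodic complex. We show that $\pi$ occurs in its cohomology. If the Sen operator of $\rho_\pi$ were not scalar at a weight one embedding, a Galois conjugate of $\theta_\tau$ would contract the complex at $\pi$. The same cohomology class forces Fontaine's operator to vanish at the other embeddings.

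We rely on Rodríguez Camargo's extension of Pan's theory [RC]. Identifying partial Sen operators on very general weights, and using them to separate the factors of a tensor induction, are ideas of Jiang and Pan [JP]. Section 3 is a quantitative form of an argument of Caraiani and Tamiozzo [CT].

## 2. Set-up and quoted results

Let $S=\{\tau:k_\tau=1\}$. Then $w$ and all $k_\tau$ are odd. Theorem A can be checked after a totally real quadratic base change. This preserves cuspidality because some $\pi_\tau$ is a discrete series. So we may assume that $|\Sigma\setminus S|$ is even.

Let $B/F$ be the quaternion algebra ramified exactly at $\Sigma\setminus S$. Put $G=\mathrm{Res}_{F/\mathbb Q}B^\times$, with derived group $G^1$. Its Shimura varieties are projective of dimension $d=|S|$. They are defined over the Galois closure $L$ of $F$. Let $E\supset L$ be a sufficiently large finite extension of $\mathbb Q_p$, with ring of integers $O$.

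Fix a neat $K^p$ with $\pi^{K^p}\neq0$. Let $\mathbb T=O[T_v,S_v^{\pm1}]$ be the abstract Hecke algebra away from $p$ and the level. Take $K_p=Z\times K^1$ small, with $Z$ central and $K^1\subset G^1(\mathbb Q_p)$. The tower $X_\infty$ of tame level $K^p$ is a torsor over $X_0=X_{K^pK_p}$ under $K_0=Z_0\times K^1$, where $Z_0$ is $Z$ modulo the closure of the global units in $K^pK_p$. We may assume $K_0$ is uniform. Put $K_n=K_0^{p^n}$ and $X_n=X_\infty/K_n$. Write
$$\mathfrak g=\mathrm{Lie}(K_0)\otimes C=\mathfrak c\oplus\bigoplus_{\tau\in S}\mathfrak s_\tau,\qquad \mathfrak s_\tau\cong\mathfrak{sl}_2,$$
where $\mathfrak c$ is the sum of the centre and the $\mathfrak s_\sigma$ with $\sigma\notin S$.

Let $\tilde H^i$ be completed cohomology with coefficients in $E$, and put $H=\tilde H^d$. Let $H^{(n)}$ be the Banach space of $K_n$-analytic vectors of $H\hat\otimes_EC$, and put $H^{\rm la}=\bigcup_n H^{(n)}$.

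A regular weight $\lambda=(k',w')$ gives an algebraic representation $V_\lambda=\bigotimes_\tau\mathrm{Sym}^{k'_\tau-2}\otimes\det^{(w'-k'_\tau+2)/2}$. If $w'=w$ and $k'_\sigma=k_\sigma$ for all $\sigma\notin S$, then
$$V_\lambda|_{K_0}=U\otimes\bigotimes_{\tau\in S}\mathrm{Sym}^{k_\tau'-2}\,\mathrm{St}_\tau .$$
Here $\mathrm{St}_\tau$ is the standard representation of $K^1$ at $\tau$, and $U$ is a fixed representation on which $\mathfrak g$ acts through $\mathfrak c$. Call such a $\lambda$ *good* if the $2^d$ sums $\sum_{\tau\in S}\pm(k'_\tau-1)$ are distinct.

For $\tau\in\Sigma$ choose an extension $\tilde\tau\in G_{\mathbb Q}$. For a representation $\rho$ of $G_F$, put $\rho^\tau(g)=\rho(\tilde\tau^{-1}g\tilde\tau)$ for $g\in G_L$. Restrict it along $G_E\to G_L$, and let $\Theta^0_\tau(\rho)$ be the trace-free part of the Sen operator of $\rho^\tau\otimes_EC$. Say that $\rho$ is *de Rham at $\tau$* if the semilinear representation $\rho^\tau\otimes_EB_{\rm dR}$ is trivial. Being de Rham above $p$ is equivalent to being de Rham at every $\tau$.

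We quote five results.

**(Q1)** ([Sh], [RC, §4]) Over $C$, the space $X_\infty\sim\varprojlim X_n$ is perfectoid. In particular, smooth functions are dense on a basis of affinoids. There is an equivariant Hodge–Tate period map $X_\infty\to\prod_{\tau\in S}\mathbb P^1$. After trivialising Tate twists, automorphic bundles attached to representations of the Levi subgroup are the pullbacks of the corresponding equivariant bundles, compatibly with $G(\mathbb Q_p)$ and $\mathbb T$.

Superscripts ${\rm la}$ and ${\rm sm}$ denote the sheaves of locally analytic and smooth sections on $|X_\infty|$. For such a bundle $\mathcal V$ we have
$$\mathcal V^{\rm la}=\mathcal V^{\rm sm}\otimes_{\mathcal O^{\rm sm}}\mathcal O^{\rm la},\qquad H^i(X_\infty,\mathcal V^{\rm sm})=\varinjlim H^i(X_n,\mathcal V).$$

Put $\mathrm{St}=\bigotimes_{\tau\in S}\mathrm{St}_\tau$. Then $V=\mathrm{St}\otimes U$ is the algebraic representation above with $k'_\tau=3$ for $\tau\in S$. The quotient $\mathcal W=U\otimes\bigotimes_{\tau\in S}\mathcal O_\tau(1)$ of $V\otimes\mathcal O$ corresponds to the last step of the Hodge filtration. It is therefore the bundle of holomorphic forms of weight $(k,w)$. By Jacquet–Langlands, $\pi$ occurs in $H^0(X_\infty,\mathcal W^{\rm sm})$.

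**(Q2)** ([RC, §6]) The primitive comparison isomorphism induces $H^i(X_\infty,\mathcal O^{\rm la})\cong(\tilde H^i\hat\otimes_EC)^{\rm la}$. The horizontal nilpotent subalgebra $\mathfrak n^0$ kills $\mathcal O^{\rm la}$.

To make this explicit, fix $\tau\in S$ and a basis of $\mathrm{St}_\tau$. Let $e,f,h$ be the corresponding basis of $\mathfrak s_\tau$, and $\xi_1,\xi_2$ the corresponding sections of $\mathcal O_\tau(1)$. On the chart $\xi_1\ne0$ put $x=\xi_2/\xi_1$. As operators on $\mathcal O^{\rm la}$,
$$[e,x]=1,\qquad [h,x]=-2x,\qquad f=xh+x^2e. \tag{1}$$
The element $h+2xe$ lies in the horizontal Borel subalgebra of $\mathfrak s_\tau$ and acts as $1$ on the fibres of $\mathcal O_\tau(1)$. This characterises it modulo $\mathfrak n^0$. Hence
$$\theta_\tau=h+2xe+1$$
is a global $\mathcal O^{\rm sm}$-linear operator. The $\theta_\tau$ commute with each other, with $G(\mathbb Q_p)$ and with $\mathbb T$. By (1),
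$$\theta_\tau^2=\Omega_\tau:=(h+1)^2+4fe .$$

**(Q3)** ([RC, §7]) The arithmetic Sen operator of $H^{\rm la}$ is minus the horizontal derivative along the Hodge cocharacter. In our notation it is the sum of $\frac12\sum_{\tau\in S}\pm\theta_\tau$ (with fixed signs), a central element of $\mathfrak g$, and a constant.

**(Q4)** (Reimann [Re]; semisimplicity is due to Nekovář [Ne]) Let $y$ be cuspidal of regular weight $\lambda$. As a representation of $G_L$, the $y$-eigenspace of $H^d(X_n,V_\lambda)\otimes\overline{\mathbb Q}_p$ is a direct sum of copies of a character twist of $\bigotimes_{\tau\in S}\rho_y^\tau$.

**(Q5)** ([Sen]; see [JP, §2.2]) Let $\mathcal E$ be a Banach $E$-algebra and $G_E\to\mathcal E^\times$ a norm-continuous homomorphism. It has a Sen operator in $\mathcal E\hat\otimes_EC$. This is functorial in $\mathcal E$, and is the usual operator for matrix algebras.

## 3. Cohomology outside the middle degree

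Let $\tilde F$ be the compositum of $F$ with an imaginary quadratic field. Choose a prime $\ell\neq p$ that splits completely in $\tilde F$ and is prime to the level. For $\mathfrak l\mid\ell$ in $F$ put
$$D_{\mathfrak l}=S_{\mathfrak l}^{-1}T_{\mathfrak l}^2-(\ell+1)^2=T'_{\mathfrak l}-\ell(\ell+1),\qquad D_0=\prod_{\mathfrak l\mid\ell}D_{\mathfrak l},$$
where $T'_{\mathfrak l}$ is the Hecke operator of $\mathrm{diag}(\ell,\ell^{-1})$. The eigenvalue of $D_{\mathfrak l}$ vanishes exactly when the Satake parameters have ratio $\ell^{\pm1}$. So $D_0$ kills one-dimensional automorphic representations. By genericity it is nonzero on cuspidal representations unramified above $\ell$, including $\pi$.

**Proposition 3.1.** *There are positive integers $c,N$ such that $cD_0^N$ kills $H^i(X_0,M)$ for all $i\ne d$ and all finite $p$-primary $K_0$-modules $M$.*

*Proof.* The operators $T'_{\mathfrak l}$ are self-adjoint, so by Poincaré duality we may assume $i<d$.

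We first pass to a unitary group. The field $\tilde F$ embeds in $B$. This makes $B$ a hermitian plane with special unitary group $G^1$, of signature $(1,1)$ at $S$ and definite elsewhere. Let $G'$ be its similitude group with rational multiplier. Choose a neat level $K'\subset G'(\mathbb A_f)$, hyperspecial at $\ell$, with $K'_p$ the product of a central subgroup and an open subgroup of $K^1$. Then $M$ defines a local system on the Shimura variety $X'$ of level $K'$. The neutral component of $X'$ is
$$Y=G^1(\mathbb Q)\backslash\big(\mathfrak H^S\times G^1(\mathbb A_f)\big)/(K'\cap G^1(\mathbb A_f)).$$

For $K'$ small, $Y$ is a finite cover of each component of $X_0(\mathbb C)$, through right translation by an element of $G(\mathbb A_f^{p\ell})$. These maps and the inclusion $Y\subset X'$ respect $M$. They also respect $T'_{\mathfrak l}$, since for all three groups its cosets are the vertices at distance two in the tree. The kernel of pullback along a finite cover is killed by its degree. So it suffices to show that $D_0^{2^d}$ kills $H^i(X',M)$.

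The PEL variety $X'$ has a smooth model at $\ell$. This model is projective because the hermitian form is definite at some place [La]. We may therefore compute on its geometric special fibre $\mathcal X$. The universal $\ell$-divisible group is $\prod_{\mathfrak l}(\mathcal H_{\mathfrak l}\times\mathcal H_{\mathfrak l}^\vee)$ with $\mathcal H_{\mathfrak l}$ of height $2$. For $d$ of the primes $\mathfrak l$ it has dimension $1$. For the others it is étale or multiplicative.

For a subset $J$ of these $d$ primes, let $\mathcal X_J$ be the reduced locus where exactly the $\mathcal H_{\mathfrak l}$ with $\mathfrak l\in J$ are supersingular. The ordinary locus $\mathcal X_\emptyset$ is smooth. It is affine, being the nonvanishing locus of the Hasse invariant, a section of an ample bundle. Hence $H^i_c(\mathcal X_\emptyset,M)=0$ for $i<d$.

If $\dim\mathcal H_{\mathfrak l}=1$, then $T_{\mathfrak l}=\mathrm{tr}_{p_1}\circ p_2^*$ for the correspondence classifying subgroups of order $\ell$ in $\mathcal H_{\mathfrak l}$. On the integral model, $p_1$ is finite flat of degree $\ell+1$: by Serre–Tate theory this follows from the case of elliptic curves [KM, Ch. 6]. The correspondence preserves the strata, and the trace commutes with base change. So $T_{\mathfrak l}$ is compatible with specialisation and excision.

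Suppose $\mathfrak l\in J$. Over $\mathcal X_J$ the map $p_1$ is radicial, with a section given by the kernel of Frobenius. So $T_{\mathfrak l}=(\ell+1)\phi^*$ on $H^*_c(\mathcal X_J,M)$, where $\phi$ is the quotient by this kernel. The kernel of the square of Frobenius is $\mathcal H_{\mathfrak l}[\ell]$, so $(\phi^*)^2=S_{\mathfrak l}$. Thus $D_{\mathfrak l}$ kills $H_c^*(\mathcal X_J,M)$. There are at most $2^d$ strata, and excision finishes the proof. ∎

Let $y$ be cuspidal of regular weight $\lambda$ and tame level $K^p$. Let $N(y,n)\subset H\otimes\overline{\mathbb Q}_p$ be the space of vectors that are $V_\lambda^\vee$-isotypic under $K_n$ and have the Hecke eigenvalues of $y$. We call these *classical vectors of weight $\lambda$*.

**Corollary 3.2.** *There is a nonzero integer multiple $D$ of a power of $D_0$ such that:*

(a) *$D$ kills $\tilde H^i$ for $i\neq d$.*

(b) *On $H$ we have $D=\beta\alpha$ for continuous $K_0$-maps $H\xrightarrow{\alpha}\mathcal C(K_0,E)^m\xrightarrow{\beta}H$. The map $\beta$ sends functions that are $V_\lambda^\vee$-isotypic under $K_n$ into the sum of the $N(y,n)$ with $y$ of weight $\lambda$.*

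*Moreover, each $N(y,n)$ is a $G_L$-equivariant quotient of a finite sum of copies of the eigenspace in (Q4).*

*Proof.* Put $D_1=cD_0^N$ and $\Lambda=O[[K_0]]$. By Shapiro's lemma, $D_1$ kills completed cohomology and homology outside degree $d$. Let $P$ be the finite free complex of $\Lambda$-modules computing completed homology. Hecke operators act on $P$ up to homotopy.

Let $M$ be a finitely generated $\Lambda$-module. By passage to the limit, $D_1$ kills $H^{d+1}(\mathrm{Hom}_\Lambda(P,M))$. The spectral sequence
$$\mathrm{Ext}^a_\Lambda(H_b(P),M)\Rightarrow H^{a+b}(\mathrm{Hom}_\Lambda(P,M))$$
shows that $D_1^{d+1}$ kills $\mathrm{Ext}^1_\Lambda(H_d(P),M)$. Take for $M$ the kernel of a surjection $\Lambda^m\to H_d(P)$. Then the endomorphism $D_1^{d+1}$ of $H_d(P)$ lifts to $\Lambda^m$. Dualising gives $D_1^{d+1}=\beta_1\alpha$ on $H$.

Emerton's spectral sequence [Em] is
$$H^a(K_n,\tilde H^b\otimes V_\lambda)\Rightarrow H^{a+b}(X_n,V_\lambda).$$
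It shows that $D_1^d$ kills the cokernel of $H^d(X_n,V_\lambda)\to(H\otimes V_\lambda)^{K_n}$. The source is a semisimple Hecke module whose non-cuspidal part is killed by $D_1$. So we can take $\beta=D_1^{d+1}\beta_1$ and $D=D_1^{2d+2}$. The last assertion follows because $D_1$ is invertible on $N(y,n)$. ∎

## 4. A periodic complex

### A Poincaré lemma

The next argument is the integration argument of Berger–Colmez [BC2] and Pan.

**Lemma 4.1.** *Let $\mathcal A$ be a commutative Banach $C$-algebra on which an open subgroup of $K_0$ acts continuously by isometric automorphisms, with dense smooth vectors. Let $\mathfrak a\subset\mathfrak g$ be a subalgebra. Suppose there are $u_1,\dots,u_r\in\mathcal A^{\rm la}$ such that the forms $du_j:X\mapsto Xu_j$ are a basis of $\mathfrak a^\vee\otimes\mathcal A^{\rm la}$. Then $H^i(\mathfrak a,\mathcal A^{\rm la})=0$ for $i>0$.*

*Proof.* Let $\partial_j\in\mathcal A^{\rm la}\otimes\mathfrak a$ be the dual basis. In the basis of exterior products of the closed forms $du_j$, the Chevalley–Eilenberg complex is the Koszul complex of the $\partial_j$, which therefore commute. It suffices to show that $\partial_j$ is surjective on $\bigcap_{i<j}\ker\partial_i$.

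Let $\psi$ lie in this intersection. Choose $m$ such that $\psi$, $u_j$ and the coefficients of the $\partial_i$ are $K_m$-analytic. Let $\kappa$ bound the norm of $\partial_j$ on $K_m$-analytic vectors. Choose a smooth $u'$ with $\kappa\|u_j-u'\|<1/p$. For $n\gg m$, the $K_n$-analytic norm of $u_j-u'$ equals its norm [BC2, §2]. So
$$\Psi=\sum_{s\ge0}(-1)^s\frac{(u_j-u')^{s+1}}{(s+1)!}\,\partial_j^s\psi$$
converges in the $K_n$-analytic vectors. It satisfies $\partial_j\Psi=\psi$ and $\partial_i\Psi=0$ for $i<j$. ∎

Put $\mathcal F=(\mathcal O^{\rm la}\otimes U)^{\mathfrak c}$ and $\mathbf M=(H^{\rm la}\otimes U)^{\mathfrak c}[1/D]$. On a product of charts put $\xi=\prod_{\tau\in S}\xi_{1,\tau}$ and $\mathfrak b=\bigoplus_{\tau\in S}\langle h_\tau,e_\tau\rangle$. There $(\mathcal W^{\rm la})^{\mathfrak c}=\xi\mathcal F$.

**Lemma 4.2.**

(a) *On such a chart, the sheaf $H^i(\mathfrak b,\xi\mathcal F)$ is $\mathcal W^{\rm sm}$ for $i=0$ and is zero for $i>0$.*

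(b) *The group $H^i(X_\infty,\mathcal F)[1/D]$ is $\mathbf M$ for $i=d$ and is zero otherwise.*

*Proof.* We check that differentials of sections of $\mathcal O^{\rm la}$ span $(\mathfrak b\oplus\mathfrak c)^\vee$ at each point $z$. Suppose $X\in(\mathfrak b\oplus\mathfrak c)\otimes k(z)$ is killed by all of them.

- The group $Z_0$ acts on $\pi_0(X_\infty)$ with open orbits and finite stabilisers, and $K^1$ acts trivially. Locally analytic functions on $\pi_0(X_\infty)$ show that the central component of $X$ is zero.
- For $\sigma\notin S$, the bundle $\mathfrak s_\sigma\otimes\mathcal O$ is automorphic. The matrix $Q$ of a local basis of smooth sections satisfies $XQ=-\mathrm{ad}(X_\sigma)Q$. So $X_\sigma=0$.
- For $\tau\in S$, the bundle $\mathcal O_\tau(2)$ with trivial central action is automorphic. Write $\xi_1^2=us$ with $s$ a smooth generator. Then $u$ is a unit, $eu=0$, $hu=2u$, and $e(x)=1$. So $X_\tau=0$.

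A locally analytic function that does not vanish at $z$ has a locally analytic inverse near $z$. So by (Q1), Lemma 4.1 applies on small affinoids, both to $\mathfrak c$ and to $\mathfrak b\oplus\mathfrak c$. By (1), the $(\mathfrak b\oplus\mathfrak c)$-invariants of $\mathcal O^{\rm la}$ are $\mathcal O^{\rm sm}$. Tensoring with $\mathcal W^{\rm sm}$ and applying Hochschild–Serre gives (a).

Since $\mathfrak c$ kills $\xi$, we also see that the $\mathfrak c$-cochain complex of $\mathcal O^{\rm la}\otimes U$ resolves $\mathcal F$. By (Q2) and Corollary 3.2(a),
$$H^{d+i}(X_\infty,\mathcal F)[1/D]=H^i(\mathfrak c,H^{\rm la}\otimes U)[1/D].$$
Lemma 4.1 also applies to $\mathcal C(K_0,C)$ with the right translation action. The module $\mathcal C^{\rm la}(K_0,C)\otimes U$ has a basis of invariant vectors $g\mapsto g^{-1}u$. So its higher $\mathfrak c$-cohomology vanishes. By Corollary 3.2(b), $D$ kills $H^i(\mathfrak c,H^{\rm la}\otimes U)$ for $i>0$. ∎

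### The complex

Let $M$ be a $\bigoplus_{\tau\in S}\mathfrak s_\tau$-module with commuting endomorphisms $\theta_\tau$ such that $\theta_\tau^2=\Omega_\tau$. On $\mathrm{St}_\tau\otimes M$ define the Dirac operator
$$\Delta_\tau=1+h\otimes h+2e\otimes f+2f\otimes e=\begin{pmatrix}1+h&2f\\2e&1-h\end{pmatrix}.$$
It is independent of the basis, and $\Delta_\tau^2=\Omega_\tau$.

Order $S$ and put
$$\mathsf K(M)=\bigoplus_{J\subset S}\mathrm{St}\otimes M,$$
graded by $|J| \bmod 2$. Put $\epsilon(J,\tau)=(-1)^{\#\{\sigma\in J:\ \sigma<\tau\}}$. Define $\delta_\tau$ on the $J$-summand as follows:

- if $\tau\notin J$, it is $\epsilon(J,\tau)(\Delta_\tau+\theta_\tau)$, with values in the summand $J\cup\{\tau\}$;
- if $\tau\in J$, it is $\epsilon(J,\tau)(\Delta_\tau-\theta_\tau)$, with values in the summand $J\setminus\{\tau\}$.

Then $\delta=\sum\delta_\tau$ has square zero. We regard $\mathsf K(M)$ as a $2$-periodic complex. Since $\mathrm{St}\otimes\mathcal F=(V\otimes\mathcal O^{\rm la})^{\mathfrak c}$, the complex $\mathsf K(\mathcal F)$ is a $G(\mathbb Q_p)$-equivariant complex of $\mathcal O^{\rm sm}$-modules.

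**Proposition 4.3.** *The odd cohomology sheaf of $\mathsf K(\mathcal F)$ is zero. Projection to the summand $J=\emptyset$, followed by $V\otimes\mathcal O^{\rm la}\to\mathcal W^{\rm la}$, identifies the even cohomology sheaf with $\mathcal W^{\rm sm}$.*

*Proof.* Work on a chart and put $P=\begin{pmatrix}1&x\\0&1\end{pmatrix}$. Multiplying out and using (1) gives
$$\Delta_\tau+\theta_\tau=2P\begin{pmatrix}h+1&0\\e&0\end{pmatrix}P,\qquad 
\Delta_\tau-\theta_\tau=2P^{-1}\begin{pmatrix}0&0\\e&1-h\end{pmatrix}P^{-1}.$$
Change coordinates by $P$ on the summands with $\tau\notin J$, and by $P^{-1}$ on the others. Up to the factor $2$, the complex in the direction $\tau$ becomes
$$\mathcal F\xrightarrow{\ m\mapsto((h+1)m,\ em)\ }\mathcal F^2\xrightarrow{\ (m_1,m_2)\mapsto em_1-(h-1)m_2\ }\mathcal F,$$
with its grading reduced modulo $2$. This is the Chevalley–Eilenberg complex of $\langle h,e\rangle$ acting on $\xi_1\mathcal F$.

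The function $x_\tau$ commutes with all operators indexed by $\tau'\neq\tau$, so we can make these changes for all $\tau$ at once. They identify $\mathsf K(\mathcal F)$ with the Chevalley–Eilenberg complex of $\mathfrak b$ on $\xi\mathcal F$, graded modulo $2$. The projection to cochains of degree zero is the stated map, because $\xi_1(m_1+xm_2)=\xi_1m_1+\xi_2m_2$. Now apply Lemma 4.2(a). ∎

The space $|X_\infty|$ is spectral of dimension $d$, so it has finite cohomological dimension. Both hypercohomology spectral sequences of a periodic complex therefore converge. Let $\mathbb H$ be the sum of the even and odd hypercohomology of $\mathsf K(\mathcal F)$.

**Proposition 4.4.** *The $\mathbb T$-module $\mathbb H$ has a finite filtration by subquotients of the groups $H^i(X_\infty,\mathcal W^{\rm sm})$. It surjects onto $H^0(X_\infty,\mathcal W^{\rm sm})$, and*
$$\mathbb H[1/D]\cong H^*(\mathsf K(\mathbf M)).$$

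*Proof.* One spectral sequence and Proposition 4.3 give the filtration. The other and Lemma 4.2(b) give the isomorphism. It remains to show that the edge map to $H^0(X_\infty,\mathcal W^{\rm sm})$ is onto.

Consider $\mathcal K'=\mathsf K(\mathcal F)\otimes_{\mathcal O^{\rm sm}}\mathcal W^{{\rm sm},\vee}$. Its even cohomology sheaf is $\mathcal End(\mathcal W)^{\rm sm}$. The successive differentials of the identity section are $G(\mathbb Q_p)$-invariant elements of subquotients of $H^r(X_\infty,\mathcal End(\mathcal W)^{\rm sm})$ with $r>0$.

By the Dolbeault description of coherent cohomology [Ha], this group is a direct sum of $p$-components of automorphic representations $\pi'$ of $G$. If $\pi'_p$ is trivial, then $\pi'$ is one-dimensional by strong approximation. Its contribution is then computed from $\mathrm{Hom}_{K_\infty}(\bigwedge^r\mathfrak p^-,\pi'_\infty\otimes\mathrm{End}\,U)$. This space vanishes for $r>0$: the torus $\mathrm{SO}(2)^S$ acts trivially on the target and has no invariants on the source. So the trivial representation is not a subquotient, and all the differentials vanish.

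Hence the identity lifts to a hypercohomology class of $\mathcal K'$. A global section $s$ of $\mathcal W^{\rm sm}$ defines a map of complexes $\mathcal K'\to\mathsf K(\mathcal F)$. This map sends that class to a lift of $s$. ∎

## 5. Interpolation

**Lemma 5.1.** *Each $\theta_\tau$ is a continuous endomorphism of $H^{(n)}$.*

*Proof.* The space $|X_\infty|$ has countably many quasicompact opens. So every class in $H^{\rm la}$ is represented in one of countably many Banach spaces $Z_j$ of $K_m$-analytic cocycles on finite truncated hypercovers. We take the hypercovers subordinate to the charts and $m$ large, so that $\theta_\tau$ is continuous on each $Z_j$. The maps $Z_j\to H\hat\otimes C$ are continuous, by the integral primitive comparison theorem.

By Baire's theorem, one of the Banach spaces $Z_j\times_{H\hat\otimes C}H^{(n)}$ surjects onto $H^{(n)}$. By the open mapping theorem, $\theta_\tau:H^{(n)}\to H\hat\otimes C$ is continuous. It is $K_n$-equivariant, so it induces a continuous map on $K_n$-analytic vectors. ∎

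Let $\Pi\subset H$ be the closure of the $E$-rational span of the classical vectors, and let $\Pi^\circ$ be its unit ball. Locally constant functions are dense in $\mathcal C(K_0,E)$, so Corollary 3.2(b) gives $DH\subset\Pi$. Define $\Pi^{(n)}\subset H^{(n)}$ as for $H$.

The classical eigensystems have finitely many reductions, since each occurs in the finite-dimensional space $(\Pi^\circ/\varpi)^{K_0}$. Consider the corresponding residual determinants of $G_F$, together with that of $\rho_\pi$. Let $R$ be the product of their universal deformation rings, unramified away from $p$ and the level [Ch]. It is Noetherian and semilocal; let $\mathfrak m$ be its radical. By Chebotarev, the natural map $\mathbb T\to R$ has dense image. Choose $z_1,\dots,z_s\in\mathbb T$ which generate $R$ topologically.

The closure of $\mathbb T$ in the profinite ring $\mathrm{End}_{K_0}(\Pi^\circ)$ embeds in the product of the coefficient rings of the classical eigensystems. By compactness it has the same image there as $R$. So $R$ acts continuously on $\Pi$.

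Put
$$\mathbf M_n=(H^{(n)}\otimes U)^{\mathfrak c}[1/D]=(\Pi^{(n)}\otimes U)^{\mathfrak c}[1/D].$$
Then $\mathbf M=\bigcup_n\mathbf M_n$. The next lemma follows an argument of Pan [P3].

**Lemma 5.2.** *There is an increasing sequence of affinoids $\mathrm{Sp}\,A_n$ in the generic fibre of $\mathrm{Spf}\,R$ such that the action of $R$ on $\Pi^{(n)}$ extends continuously to $A_n\hat\otimes_EC$. The resulting action on $\mathbf M_n$ commutes with $\mathfrak g$ and with the $\theta_\tau$.*

*Proof.* Let $\mathcal C_n$ be the unit ball of the analytic functions on $K_n$. The unit ball of $\Pi^{K_n\text{-an}}$ is $(\Pi^\circ\hat\otimes\mathcal C_n)^{K_n}$. Some open subgroup $K''$ acts trivially on $\mathcal C_n/p$. So this unit ball, modulo $p$, embeds in $(\Pi^\circ/p)^{K''}\otimes\mathcal C_n/p$.

The finite module $(\Pi^\circ/p)^{K''}$ is killed by some $\mathfrak m^{j}$. Take $A_n=R[\mathfrak m^j/p]^\wedge[1/p]$, with $j$ increasing in $n$. The continuous endomorphism $D\theta_\tau$ of $\Pi^{(n)}$ commutes with $\mathbb T[1/p]$, which is dense in $A_n$. So it commutes with $A_n$. The same holds for $\mathfrak g$. ∎

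Call $y$, and the vectors of $N(y,n)$, *good* if the weight of $y$ is good.

**Lemma 5.3.** *Let $m\in(H^{\rm la}\otimes U)^{\mathfrak c}$. For all large $n$, the vector $Dm$ lies in the closure in $\Pi^{(n)}\otimes U$ of the $C$-span of the spaces $N(y,n)\otimes U$ with $y$ good.*

*Proof.* By Corollary 3.2(b), it suffices to approximate elements of $(\mathcal C^{\rm la}(K_0,C)\otimes U)^{\mathfrak c}$ using locally algebraic functions of good weights. Such an element is $g\mapsto g^{-1}\psi(g)$, where the coordinates of $\psi$ are killed by $\mathfrak c$. The factor $g^{-1}$ contributes matrix coefficients of $U^\vee$.

So we must approximate a $\mathfrak c$-invariant function, on each small coset, by sums of matrix coefficients of $\bigotimes_{\tau\in S}\mathrm{Sym}^{m_\tau}$. Here the $m_\tau$ must be odd and the sums $\sum\pm(m_\tau+1)$ distinct. By translation we may work near $1$.

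There the function is a convergent power series in the entries of $\tau(g)-1$ for $\tau\in S$, where $\tau(g)\in\mathrm{SL}_2$ comes from the $K^1$-component of $g$. So we may assume it is a polynomial. Let $\gamma_\tau$ be the upper left entry of $\tau(g)$. Expanding $1=\gamma_\tau(\gamma_\tau^2)^{-1/2}$ in powers of $\gamma_\tau^2-1$, we may further assume the polynomial is odd in each $\tau(g)$. Let $\nu$ be its degree.

Write $S=\{\tau_1,\dots,\tau_d\}$ and multiply by $\prod_i\gamma_{\tau_i}^{2p^{ij}}$. This factor tends to $1$ in the analytic norm as $j\to\infty$. By Clebsch–Gordan, the product involves only odd $m_{\tau_i}$ with $|m_{\tau_i}-2p^{ij}|\le\nu$. For large $j$ these weights are good. ∎

**Lemma 5.4** (cf. [JP]). *If $y$ is good, then $\theta_\tau$ acts on $N(y,n)\otimes C$ as $\pm2\Theta^0_\tau(\rho_y)$ in the $\tau$-th tensor factor of (Q4).*

*Proof.* The $\theta_\tau$ preserve this space, commute, and satisfy $\theta_\tau^2=(k'_\tau-1)^2$. The centre of $\mathfrak g$ acts by scalars. So (Q3), (Q4) and Corollary 3.2 give
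$$\sum_{\tau\in S}\pm\theta_\tau=c+\sum_{\tau\in S}2\Theta_\tau^0(\rho_y)$$
for a scalar $c$.

Let $\Xi$ be the set of sums $\sum\pm(k'_\tau-1)$. The spectrum of the left side lies in $\Xi$. If the space is nonzero, the spectrum of the right side is $c+\Xi$. Hence $c=0$. The $2^d$ sums are distinct, so there is a polynomial sending each sum to its $\tau$-th term. Apply it to both sides. ∎

**Proposition 5.5.** *For large $n$, the determinant of $\rho_\pi$ is a point $x_\pi\in\mathrm{Sp}\,A_n$, and:*

(a) *$H^*(\mathsf K(\mathbf M_n))$ contains a nonzero class on which $A_n\hat\otimes C$ acts through $x_\pi$;*

(b) *$x_\pi$ lies in the Zariski closure of the good points of $\mathrm{Sp}\,A_n$.*

*Proof.* By Proposition 4.4, the algebra $E[z_1,\dots,z_s,D]$ acts locally finitely on $\mathbb H$, and the eigenvalues of $\pi$ occur in a quotient. So $\mathbb H$ contains an eigenvector $\eta$ for this algebra with those eigenvalues. Since $D(\pi)\neq0$, it remains nonzero in
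$$\mathbb H[1/D]=\varinjlim_n H^*(\mathsf K(\mathbf M_n)).$$

For large $n$, the class $\eta$ is defined at level $n$, and the finitely many relations $z_i\eta=z_i(\pi)\eta$ hold there. Thus $A_n/(z_i-z_i(\pi))_i$ is a nonzero affinoid algebra in which $E$ is dense, so it equals $E$. The resulting continuous character of $R$ agrees with that of $\rho_\pi$ on the $z_i$, and hence everywhere. This proves (a).

After multiplying by a power of $D$, represent $\eta$ by a cycle whose finitely many coordinates have the form $Dm$. Enlarge $n$ as in Lemma 5.3. A function in $A_n$ vanishing at all good points kills this cycle, by continuity. It therefore kills $\eta$, so it vanishes at $x_\pi$. ∎

## 6. Proof of Theorem A

The universal Cayley–Hamilton algebra over $R$ is a finite $R$-module [WE, Prop. 3.6]. Its base change $\mathcal E_n$ to $A_n$ is a Banach algebra with an $A_n$-linear trace and a continuous homomorphism $\varrho:G_F\to\mathcal E_n^\times$. Fix $n$ as in Proposition 5.5. Note that $\det\rho_\pi$ is $\varepsilon^{-(w+1)}$ times a character of finite order.

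### Embeddings of weight one

Let $\tau\in S$. By (Q5), $\varrho^\tau$ has a Sen operator. Let $\Theta^0\in\mathcal E_n\hat\otimes C$ be its trace-free part. For $g\in G_L$ put
$$\varphi_g=4\,\mathrm{tr}\big(\Theta^0\,\varrho^\tau(g)\,\Theta^0\,\varrho^\tau(g)^{-1}\big)\in A_n\hat\otimes C.$$
These functions are compatible as $n$ varies.

Let $g$ act $C$-linearly on $H\hat\otimes C$, and put $\theta'=g\theta_\tau g^{-1}$. This operator commutes with $\mathfrak g$. We claim that on $\mathbf M_n$
$$\theta_\tau\theta'+\theta'\theta_\tau=\varphi_g,\qquad[\theta',\theta_{\tau'}]=0\quad(\tau'\in S\setminus\{\tau\}). \tag{2}$$

On good vectors, Lemma 5.4 shows that $\theta'$ acts in the $\tau$-th tensor factor, as the conjugate of $\pm2\Theta^0_\tau(\rho_y)$ by $\rho_y^\tau(g)$. Trace-free $2\times2$ matrices satisfy $XY+YX=\mathrm{tr}(XY)$. So (2) holds on good vectors. For every $n'\geq n$, all terms of (2) are continuous maps $\Pi^{(n')}\to H^{(n')}$. By Lemma 5.3, (2) holds on all vectors $Dm$, and hence on $\mathbf M_n$.

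Define an odd endomorphism $\mathsf s$ of $\mathsf K(\mathbf M_n)$ like $\delta_\tau$, replacing $\Delta_\tau+\theta_\tau$ by $-\theta'$ and $\Delta_\tau-\theta_\tau$ by $\theta'$. By (2), $\mathsf s$ anticommutes with $\delta_{\tau'}$ for $\tau'\ne\tau$. Since $\theta'$ commutes with $\Delta_\tau$,
$$\theta'(\Delta_\tau+\theta_\tau)-(\Delta_\tau-\theta_\tau)\theta'=\varphi_g=(\Delta_\tau+\theta_\tau)\theta'-\theta'(\Delta_\tau-\theta_\tau).$$
Thus $\mathsf s\delta+\delta\mathsf s=\varphi_g$, and $\varphi_g$ kills $H^*(\mathsf K(\mathbf M_n))$. Proposition 5.5(a) now gives $\varphi_g(x_\pi)=0$. Writing $\Theta=\Theta^0_\tau(\rho_\pi)$, this says
$$\mathrm{tr}\big(\Theta\,\rho_\pi^\tau(g)\,\Theta\,\rho_\pi^\tau(g)^{-1}\big)=0\qquad\text{for all }g\in G_L .$$

Taking $g=1$ shows that $\Theta$ is nilpotent. Suppose $\Theta\neq0$. Two nonzero nilpotent $2\times2$ matrices whose product has trace zero have the same kernel. So the line $\ker\Theta$ is stable under $G_L$. The restriction of $\rho_\pi$ to $G_L$ is semisimple, so $\rho_\pi^\tau$ is a sum of two characters. Its Sen operator is then diagonal, a contradiction.

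Hence the Sen operator of $\rho_\pi^\tau$ is scalar. By the determinant, the scalar is the integer $-(w+1)/2$. So $\rho_\pi^\tau\otimes_EC$ is Hodge–Tate with the single weight $a_\tau=b_\tau$. It follows that $\rho_\pi$ is de Rham at $\tau$, because $H^1(G_E,C(j))=0$ for $j>0$.

### The other embeddings

Let $\sigma\notin S$, and write $a=a_\sigma<b=b_\sigma$. Let $\mathcal V$ be a locally free family of $G_E$-representations over an $E$-affinoid $A$. For large $N$, the module $\mathcal V\hat\otimes_EB_{\rm dR}^+/t^{b-a+1}$ descends to a finite projective module over $A\otimes_EE(\mu_{p^N})[t]/t^{b-a+1}$. The descended module carries the operator $\nabla$ given by the Lie algebra of the cyclotomic Galois group. This construction commutes with base change [BC1, Be].

Consider the conditions
$$(\nabla+a)(\nabla+b)\equiv0\pmod t,\qquad\prod_{j=-b}^{b-2a}(\nabla-j)=0. \tag{3}$$
They define a Zariski closed subset of $\mathrm{Sp}\,A$. They hold at every point that is de Rham with weights in $\{a,b\}$.

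Conversely, the first condition says that the point is Hodge–Tate with weights in $\{a,b\}$. The second makes $\nabla$ semisimple. Fontaine's operator is the nilpotent part of $\nabla$ on its generalised $(-a)$-eigenspace, so it vanishes. The point is therefore de Rham for the given embedding ([Fo]; see [P2, §6.1]).

Let $\mathcal Z$ be a reduced irreducible component through $x_\pi$ of the closure in Proposition 5.5(b). Good points are Zariski dense in $\mathcal Z$. The absolutely irreducible locus $\mathcal Z^{\rm irr}$ is Zariski open and contains $x_\pi$. Over it, $\mathcal E_n$ is an Azumaya algebra of rank $4$ [Ch]. Its geometric fibre at $y$ is $\rho_y^{\oplus2}$ under left multiplication.

Choose a blow-up $\mathcal Z'\to\mathcal Z$, with centre outside $\mathcal Z^{\rm irr}$, on which the pullback of $\mathcal E_n$ modulo torsion is locally free. Let $G_E$ act on this bundle through $\varrho^\sigma$. Then (3) defines a closed analytic subset of $\mathcal Z'$, whose image in $\mathcal Z$ is closed by properness.

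Every good $\rho_y$ is de Rham at $\sigma$ with weights $a,b$, by the regular case [Sk]. So the image contains all good points of $\mathcal Z^{\rm irr}$, and hence contains $x_\pi$. Thus $\rho_\pi$ is de Rham at $\sigma$ with weights in $\{a,b\}$. The two weights sum to $w+1=a+b$, so they are $a$ and $b$. This proves Theorem A. ∎

## 7. Proof of Theorem B

Let $r$ and $r'$ be the semisimplified Weil group representations underlying $\mathrm{WD}(\rho_\pi|_{G_{F_v}})$ and $r(\pi_v)$. The first is defined by Theorem A and the $p$-adic monodromy theorem. They have the same determinant.

**Iwahori level.** Suppose first that $\pi$ has Iwahori-fixed vectors at all places above $p$. An eigenvector for the $U$-operators gives a point of the cuspidal Hilbert eigenvariety [AIP]. Its unnormalised $U_v$-eigenvalue $\alpha_v$ is a Frobenius eigenvalue of $r'$.

Near this point there is a family of Galois representations, because $\rho_\pi$ is irreducible. Classical points of regular weight and Iwahori level are Zariski dense in a neighbourhood, by small slope classicality [Bi].

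At each classical point, take the rank one crystalline $(\varphi,\Gamma)$-module with linearised Frobenius $\alpha_v$ and weights $a_\tau$. These modules interpolate, because the weight character and the normalised eigenvalue $\alpha_v\prod_{\tau\mid v}\tau(\varpi_v)^{-a_\tau}$ are analytic. At points of regular weight, this module maps nontrivially to $D_{\rm rig}$ of the Galois representation, by [Sk].

The existence of a nonzero map is a closed condition, because $(\varphi,\Gamma)$-cohomology is computed by a perfect complex in degrees $[0,2]$ compatible with base change [KPX]. So such a map exists at our point. Hence $r$ contains the unramified character with Frobenius eigenvalue $\alpha_v$. Since $\det r=\det r'$, we get $r\cong r'$.

**The general case.** It suffices to compare the traces of $r$ and $r'$ at each $g\in W_{F_v}$ outside inertia. Indeed, for $g$ in inertia and $\Phi$ a Frobenius lift, the traces of $g\Phi^j$ form a linear recurrence with nonzero roots.

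Given such a $g$, choose a finite extension $L_v/F_v$ such that $g\in W_{L_v}$ and $r'|_{W_{L_v}}$ is unramified. Choose a solvable totally real Galois extension $F''/F$ with a subfield $F'$ that has a place $v'\mid v$ with completion $L_v$.

There is a cuspidal $\pi'$ over $F'$, of partial weight one, with $\rho_{\pi'}=\rho_\pi|_{G_{F'}}$. To construct it, base change to $F''$ and descend through cyclic extensions of prime degree. At each step, strong multiplicity one gives Galois invariance. Irreducibility then shows that a twist of the descent has the required Galois representation.

Jarvis's theorem, for a coefficient prime other than $p$, gives $r(\pi'_{v'})^{\rm ss}\cong r'|_{W_{L_v}}$. So $\pi'_{v'}$ has an Iwahori-fixed vector. A further solvable totally real base change, split at $v'$, gives Iwahori-fixed vectors at all places above $p$. The first case shows that $r|_{W_{L_v}}\cong r'|_{W_{L_v}}$. So the traces at $g$ agree, and $r\cong r'$.

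If $\pi_v$ is not special, then $r'$ is not of the form $\chi\oplus\chi|\cdot|$, since $\pi_v$ is generic. It then admits no nonzero monodromy operator. This gives the remaining assertions. ∎
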